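# Bombieri–Lang, Vojta, and the Batyrev–Manin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** McKinnon showed that Vojta's Main Conjecture implies the Batyrev–Manin conjecture for K3 surfaces. We show that it implies the Batyrev–Manin upper bound for every smooth projective variety. For Fano varieties the Bombieri–Lang conjecture already suffices. Bombieri–Lang also implies that there are $O(B^{1+\varepsilon})$ number fields of given degree and discriminant at most $B$, and that $G(n)\le 4n$ in Waring's problem. Finally, Vojta's conjecture implies the $\ell$-torsion conjecture for class groups and Malle's upper bound for every finite group.

## 1. Introduction

Let $X$ be a smooth projective variety over a number field $k$. Let $L$ be a big divisor on $X$, with height $H_L=e^{h_L}$ relative to $k$. Put
$$\mathcal N(U,L,B)=\#\{x\in U(k):H_L(x)\le B\},\qquad a(X,L)=\inf\{t:K_X+tL\text{ is big}\}.$$
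Batyrev and Manin [BM] conjectured that, for $L$ ample and $\varepsilon>0$, some dense open set $U$ satisfies $\mathcal N(U,L,B)\ll B^{a(X,L)+\varepsilon}$.

Each of our theorems assumes one of the following two conjectures. The second implies the first.

**(BL)** *Bombieri–Lang.* The rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.

**(V)** *Vojta's Main Conjecture* [Vo, 3.4.3]. Let $V$ be a smooth projective variety over a number field, $\Gamma$ a reduced simple normal crossings (snc) divisor, $A$ a big divisor, $\Sigma$ a finite set of places, and $\varepsilon>0$. Then
$$m_\Sigma(\Gamma,x)+h_{K_V}(x)\le\varepsilon h_A(x)+O(1)$$
for all rational points $x$ of some dense open subset.

### Results

**Theorem A.** *Let $L$ be a big and semiample divisor on $X$ with integer coefficients, for example an ample one. Put $a=a(X,L)$. For every $\varepsilon>0$ there is a dense open $U\subset X$ such that*

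1. *under (V), $\ \mathcal N(U,L,B)\ll B^{\max(a,0)+\varepsilon}$;*
2. *under (BL), $\ \mathcal N(U,L,B)\ll B^{\max(a,1)+\varepsilon}$.*

If $a<0$, then $X$ is of general type and one can take $U(k)$ empty. So (V) implies the Batyrev–Manin bound in every case.

**Corollary B.** *Assume (BL). Every smooth Fano variety satisfies the Batyrev–Manin bound for every ample $L$. It also has a dense open set $U$, independent of $\varepsilon$, with*
$$\mathcal N(U,-K_X,B)\ll_\varepsilon B^{1+\varepsilon}.$$
*Every smooth surface of degree at least $3$ in $\mathbb P^3$ has $O(B^{1+\varepsilon})$ points of height at most $B$ off its lines.*

Write $\Delta_K$ for the absolute value of the discriminant of $K$. Write $G(n)$ for the least $u$ such that every large integer is a sum of at most $u$ positive $n$-th powers.

**Theorem C.** *Assume (BL).*

1. *There are $O_{n,\varepsilon}(B^{1+\varepsilon})$ number fields $K$ of degree $n$ with $\Delta_K\le B$.*
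2. *If $n\ge3$ is not a power of $2$, then $G(n)\le 2n+1$. If $n\ge4$ is a power of $2$, then $G(n)=4n$.*

The next theorem bounds the number of solutions of a Diophantine system by that of its linearization. It has no exceptional set and is uniform in the coefficients.

**Theorem D.** *Assume (V) over $\mathbb Q$. Given $M,d,\varepsilon$, there is a constant $C$ with the following property. Let $f$ be any system of polynomials of degree at most $d$ in $\mathbb Q[x_1,\dots,x_M]$. Let $\mathcal B=\prod[-B_i,B_i]$ with $1\le B_i\le B$, and let $Q\ge1$. Then at most $CQ$ points $x\in\mathcal B\cap\mathbb Z^M$ satisfy*
$$f(x)=0\quad\text{and}\quad\#\{\xi\in B^\varepsilon\mathcal B\cap\mathbb Z^M:df_x(\xi)=0\}\le Q.$$

**Theorem E.** *Assume (V) over $\mathbb Q$.*

1. *Every number field $K$ of degree $n$ satisfies $|\mathrm{Cl}(K)[\ell]|\ll_{n,\ell,\varepsilon}\Delta_K^\varepsilon$.*
2. *There are $O_{n,\varepsilon}(m^\varepsilon)$ fields of degree $n$ unramified outside the primes dividing $m$.*
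3. *Let $G\le S_n$ be transitive, $n\ge2$, and put $i(G)=\min_{g\ne1}(n-\#\{\text{orbits of }g\})$. A number field $k$ has $O_{k,n,\varepsilon}(B^{1/i(G)+\varepsilon})$ extensions of degree $n$ with group $G$ and discriminant of norm at most $B$.*

Part 1 is the $\ell$-torsion conjecture, and part 2 contains the discriminant multiplicity conjecture; see [PTW]. Part 3 is the upper bound conjectured by Malle [Ma].

### Previous results

*Rational points.* McKinnon [Mc] obtained the bound $B^\varepsilon$ for varieties of nonnegative Kodaira dimension. He assumed (V) and, in dimension above two, that negative Kodaira dimension implies uniruledness. I know of no earlier deduction of the bound for general varieties with $a>0$ from either (V) or (BL). Unconditionally, it is known for special classes, such as toric varieties, flag varieties and smooth hypersurfaces in many variables. For arbitrary smooth cubic surfaces over $\mathbb Q$, the best exponent I know is Salberger's $12/7$ [Sa]. If $-K_X$ is merely big, $U$ cannot always be chosen independently of $\varepsilon$ [LT].

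*Number fields.* Theorem C(1) is known for $n\le5$, by Davenport–Heilbronn and Bhargava. For large $n$, Lemke Oliver and Thorne [LOT] proved the bound $B^{O((\log n)^2)}$. For $\ell$-torsion, Ellenberg and Venkatesh [EV2] obtained the exponent $\frac12-\frac1{2\ell(n-1)}+\varepsilon$ under GRH; see [LOZ, FSW] for recent work. Klüners and Wang [KW] proved the $\ell$-torsion conjecture for $\ell$-groups, and the discriminant multiplicity and Malle bounds for nilpotent groups. A heuristic link between the conjectures of Manin and Malle is developed in [Ya].

*Waring's problem.* Chow and Dietmann [CD] proved $G(n)\ll n$. Davidson and Wooley [DW] obtained $\limsup G(n)/n\le6.1918$. Both results are unconditional.

*The hypotheses.* According to [SU], Alpöge announced on 7 December 2026 that he and a colleague have proved Vojta's conjecture, and with it (BL). I have not examined that work, so all results here are stated conditionally. A proof of (V) would make all of them unconditional.

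### The idea

Let $S$ be a set of integer points of size $B$ on the cone $Y$ over a smooth Fano hypersurface of degree $e$ in $n$ variables. A general polynomial $F$ of degree $d=(n-e)m+2$ on $Y^m$ has level sets of general type. Under (BL), the uniformity principle of Caporaso, Harris and Mazur [CHM] makes $F$ bounded-to-one on the rational points of an open set. But $F$ takes only $O(B^d)$ values on $S^m$. This suggests $|S|\ll B^{n-e+2/m}$, and $m$ is arbitrary.

The obstacle is that $S$ may lie on subvarieties that move with $B$, so that $S^m$ misses the open set. Section 3 removes this obstacle.

## 2. Conventions and quoted results

Varieties are geometrically integral and quasi-projective. For $\mathbb Q$-divisors, $D\succeq D'$ means that $D-D'$ is $\mathbb Q$-linearly equivalent to an effective divisor. In that case $h_D\ge h_{D'}-O(1)$ on a dense open set.

A set $\mathcal I\subset(V\setminus\Gamma)(k)$ is *integral* if $h_\Gamma=m_\Sigma(\Gamma,\cdot)+O(1)$ on $\mathcal I$ for some finite $\Sigma$. This property is preserved by pulling back and adding divisors. For integral $\mathcal I$, conjecture (V) gives
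$$h_{K_V+\Gamma}\le\varepsilon h_A+O(1)\quad\text{on }\mathcal I,\text{ outside a proper closed subset.}\tag{1}$$

We use the *ramification formula*. If $\rho:Z\to V$ is a dominant generically finite morphism of smooth varieties, with snc divisors $\Gamma$ and $\Gamma_Z\supset\rho^{-1}\Gamma$, then $K_Z+\Gamma_Z\succeq\rho^*(K_V+\Gamma)$.

We also use three theorems.

* **Abramovich [Ab].** For a smooth projective family of positive-dimensional varieties of general type over an irreducible base, some fibre power has a dominant rational map to a positive-dimensional variety of general type. If the family is defined over a number field, spreading out and specializing gives such a map over a number field.
* **Popa–Schnell [PS, Variant 1.6].** Let $g:Z\to\bar T$ be a morphism of projective varieties, with $Z$ smooth and $\Gamma$ snc on $Z$. Let $A$ be very ample on $\bar T$, and put $\tau=\dim\bar T$. Then $g_*\mathcal O(q(K_Z+\Gamma))\otimes\mathcal O(q(\tau+1)A)$ is globally generated for all $q\ge1$.
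* **Hacon–Jiang [HJ].** Let $X$ be smooth, projective and uniruled, and let $L$ be ample. Then the subvarieties $Y$ with $a(Y,L)>a(X,L)$ lie in a proper closed subset of $X$. Here $a(Y,L)$ is computed on a resolution.

Finally, let $K$ be a number field of degree $\nu$, and put $|\alpha|=\max_\sigma|\sigma\alpha|$. By Minkowski's reduction theory, $\mathcal O_K$ has a *reduced basis* $(\omega_i)$, satisfying
$$|\omega_i|\ge1,\qquad\prod|\omega_i|\asymp_\nu\Delta_K^{1/2},\qquad\Big|\sum a_i\omega_i\Big|\asymp_\nu\max|a_i||\omega_i|\quad(a_i\in\mathbb R).$$
If $R/\Delta_K$ is large in terms of $\nu$, the box
$$\mathcal A_K(R)=\Big\{\sum a_i\omega_i:a_i\in\mathbb Z,\ |a_i|\le R/|\omega_i|\Big\}$$
has $\asymp R^\nu\Delta_K^{-1/2}$ elements, and each $a_i$ takes at least $R^{1/2}$ values.

## 3. Large sets are dense in a family

The results of this section are unconditional.

Let $V^\circ\subset\mathbb P^N$ be a variety over $k$. Let $B_j\ge2$, and let $S_j\subset V^\circ(k)$ be finite sets of points of logarithmic height $O(\log B_j)$. In each application we fix one of two meanings for "the sequence $(S_j)$ is *large*":

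* **(L1)** $|S_j|/B_j^\gamma\to\infty$, for a given $\gamma\ge0$;
* **(L2)** $B_j\to\infty$ and $\liminf\,(\log|S_j|/\log B_j)>0$.

A *refinement* is a large sequence obtained by passing to a subsequence and to subsets. Subsets whose proportion is bounded below always give a refinement.

**Lemma 3.1.** *Let $(S_j)$ be large. After a refinement, there exist:*

* *a smooth variety $T$, open in a projective variety $\bar T$;*
* *a locally closed subvariety $\mathcal W\subset V^\circ\times T$, smooth over $T$, with geometrically irreducible fibres of dimension $w\ge1$;*
* *points $t_j\in T(k)$ with $S_j\subset\mathcal W_{t_j}$ and $h(t_j)=O(\log B_j)$.*

*They have the following properties, where $\mathcal W^r$ is the $r$-th fibre power over $T$, and $S_j^r$ is placed in its fibre over $t_j$.*

1. *For each $e$ and all large $j$, every form of degree at most $e$ vanishing on $S_j$ vanishes on $\mathcal W_{t_j}$.*
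2. *For each $r$ and each dense open $O\subset\mathcal W^r$, the proportion of $S_j^r$ lying in $O$ tends to $1$. This remains true after any further refinement.*
3. *There is an $r_0$ such that $\mathcal W^r\to(V^\circ)^r$ is birational onto its image for all $r\ge r_0$.*

*Proof.* Let $w$ be the least integer such that, for some refinement and some $d$, each $S_j$ lies in an irreducible closed $W_j\subset\mathbb P^N_{\bar k}$ of dimension $w$ and degree at most $d$. Pass to this refinement. Since $|S_j|\to\infty$, we have $w\ge1$.

For each $e$, uniformly over forms $G$ over $\bar k$ of degree at most $e$ that do not vanish identically on $W_j$,
$$\#\{x\in S_j:G(x)=0\}=o(|S_j|).\tag{2}$$
Otherwise, by Bézout's theorem, components of the intersections $W_j\cap\{G=0\}$ would contain a refinement. This contradicts the minimality of $w$. For the same reason, (2) holds for every further refinement.

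Let $t_j$ be the space of forms of degree $d$ vanishing on $S_j$. It is defined over $k$. For large $j$, by (2), it is the space of such forms vanishing on $W_j$. Since $\deg W_j\le d$, its zero set is $W_j$. On a subsequence it has constant codimension $r_0$. It is then defined by vanishing at $r_0$ points of $S_j$, so as a point of a Grassmannian it has height $O(\log B_j)$.

Pass to a subsequence for which the Zariski closure $\bar T$ of $\{t_j\}$ is minimal. Each proper closed subset of $\bar T$ then contains $t_j$ for only finitely many $j$, and $\bar T$ is a variety.

Consider the reduced incidence scheme in $\mathbb P^N\times\bar T$ whose fibre over $t$ is the zero set of $t$. By constructibility and generic flatness, over a smooth dense open $T$ it is flat, with geometrically integral fibres of dimension $w$. By (2), it lies over the closure of $V^\circ$. Let $\mathcal W$ be its open part that is smooth over $T$ and lies over $V^\circ$, and replace $T$ by the image of $\mathcal W$. By (2), only $o(|S_j|)$ points of $S_j$ lie outside $\mathcal W_{t_j}$. Discard them. Property 1 follows from (2).

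For property 2, choose a multihomogeneous form $G(x_1,\dots,x_r,t)$ that vanishes on $\mathcal W^r\setminus O$ but not on all of $\mathcal W^r$. For large $j$, the form $G(\cdot,t_j)$ is not identically zero on $W_j^r$. By (2), for all but $o(|S_j|)$ choices of $x_1\in S_j$, the form $G(x_1,\cdot,t_j)$ is not identically zero on $W_j^{r-1}$. Repeat for the other variables.

For property 3, consider the open subset of $\mathcal W^r$ where $x_1,\dots,x_{r_0}$ impose independent conditions on forms of degree $d$. It is nonempty. On it, $t$ is recovered as the space of forms vanishing at these points. ∎

Now let $V$ be smooth and projective, let $\Gamma$ be snc, and let $V^\circ=V\setminus\Gamma$. A *model* of $\mathcal W^r$ is a smooth projective compactification $Z$ with snc boundary, on which the projections extend to morphisms $\rho_i:Z\to V$ and $g:Z\to\bar T$. We fix a model $Z_1$ of $\mathcal W$, and require also that the $r$ projections to $\mathcal W$ extend to morphisms $Z\to Z_1$. Models exist by resolution of singularities. Write $\Gamma_Z$ for the reduced divisor $\bigcup\rho_i^{-1}\Gamma$, and $Z_\eta$ for the generic fibre of $g$.

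Call $(S_j)$ *generic* if every proper closed subset of $V$ meets only finitely many $S_j$.

**Lemma 3.2.** *Let $\pi:V\to P$ be a surjective morphism to a projective variety. Suppose that $(S_j)$ is generic and that each $S_j$ lies in a fibre of $\pi$. Let $D$ be a $\mathbb Q$-divisor on $V$ with $K_V+\Gamma\succeq D$ on the generic fibre of $\pi$. Then, for every model $Z$ of $\mathcal W^r$,*
$$K_Z+\Gamma_Z\succeq\sum_{i=1}^r\rho_i^*D\quad\text{on }Z_\eta.$$

*Proof.* Genericity makes $\mathcal W\to V$ dominant. By Lemma 3.1(2) with $r=2$, the map $\pi$ is constant on the fibres of $\mathcal W\to T$.

The field $k(\mathcal W)$ is generated by $k(V)$ and $k(T)$. Choose $u_1,\dots,u_c\in k(T)$ forming a transcendence basis of $k(\mathcal W)$ over $k(V)$. Over a dense open subset of $T$, the map $(\rho_1,u)$ from $Z_1$ to $V\times\mathbb A^c$ is a dominant generically finite morphism. The ramification formula gives $K_{Z_1}+\Gamma_{Z_1}\succeq\rho_1^*(K_V+\Gamma)$ on $Z_{1,\eta}$. Applying the formula again to the birational morphism $Z_\eta\to(Z_{1,\eta})^r$ gives
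$$K_Z+\Gamma_Z\succeq\sum\rho_i^*(K_V+\Gamma)\quad\text{on }Z_\eta.$$
For sufficiently ample $A$ on $P$, we have $K_V+\Gamma+\pi^*A\succeq D$ on $V$. Pull this back by the dominant maps $\rho_i$, and note that $\rho_i^*\pi^*A$ is trivial on $Z_\eta$. ∎

## 4. Uniformity in families

Part (a) below is a form of the uniformity results of [CHM, AV]. Part (b) extends McKinnon's repulsion from the diagonal to many points, using an auxiliary prime as in Heath-Brown's determinant method.

**Proposition 4.1.** *Let $\pi:V\to P$ be a surjective morphism of projective varieties, with $V\subset\mathbb P^N$ smooth.*

*(a) Assume (BL). Suppose $K_V$ is big on the generic fibre. Then, for some dense open $U\subset V$, the fibres of $U(k)\to P(k)$ have bounded size.*

*(b) Assume (V). Suppose $\Gamma$ is snc and $K_V+\Gamma\succeq0$ on the generic fibre. Let $\mathcal I\subset(V\setminus\Gamma)(k)$ be integral, and let $\varepsilon>0$. Then, for some dense open $U$, every fibre contains $O(B^\varepsilon)$ points of $\mathcal I\cap U$ of height at most $B$, uniformly in the fibre.*

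*Proof.* There are only countably many closed subsets of $V$. So if either assertion fails, there is a generic sequence $(S_j)$ with each $S_j$ in a fibre. In (a) it is large in the sense (L1), with $\gamma=0$. In (b) it lies in $\mathcal I$ and is large in the sense (L2). Apply Lemma 3.1.

(a) Apply Lemma 3.2 with $r=1$, $\Gamma=0$, and $D$ a small ample $\mathbb Q$-divisor. It shows that the generic fibre of $\mathcal W\to T$ is of general type. By Abramovich's theorem, some $\mathcal W^r$ dominates a positive-dimensional variety of general type. But $\mathcal W^r(k)$ is dense, by Lemma 3.1(2). This contradicts (BL).

(b) Choose $\theta>0$ with $|S_j|\ge B_j^{2N\theta}$ for large $j$. Fix bihomogeneous forms over $\mathcal O_k$ cutting out the boundary of $\mathcal W$ in its closure in $\mathbb P^N\times\bar T$. Call a prime $\mathfrak q$ *bad* for $x\in S_j$ if all these forms vanish at the reduction of $(x,t_j)$ modulo $\mathfrak q$. One of the forms is nonzero at $(x,t_j)$, so
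$$\sum_{\mathfrak q\text{ bad for }x}\log\mathrm N\mathfrak q=O(\log B_j).$$
Thus each $x$ has $O(1)$ bad primes of norm in $[B_j^\theta,2B_j^\theta]$. The number of primes in this range tends to infinity, so one of them, $\mathfrak q_j$, is good for at least half of $S_j$.

There are $O(B_j^{N\theta})$ points of $\mathbb P^N$ modulo $\mathfrak q_j$. After a refinement, we may therefore assume that all points of $S_j$ are congruent modulo $\mathfrak q_j$, and that $\mathfrak q_j$ is good for all of them.

Fix a large $r$ and a model $Z$ of $\mathcal W^r$. By Lemma 3.2, $K_Z+\Gamma_Z\succeq0$ on $Z_\eta$. Let $A$ be the hyperplane class of $\bar T$, and put $\tau=\dim T$. The Popa–Schnell theorem gives $K_Z+\Gamma_Z\succeq-(\tau+1)g^*A$ on $Z$.

The small diagonal of $\mathcal W^r$ is smooth of codimension $c=w(r-1)$. Choose a birational morphism $Z'\to Z$ that restricts over $\mathcal W^r$ to the blow-up of this diagonal, with $Z'$ smooth and projective and with the reduced preimage $\Gamma'$ of $\Gamma_Z$ snc. Let $E$ be the closure of the exceptional divisor of this blow-up. It occurs in the ramification divisor with multiplicity $c-1$, so
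$$K_{Z'}+\Gamma'\succeq(c-1)E-(\tau+1)g^*A.\tag{3}$$

The non-diagonal tuples $z\in S_j^r$, for all $j$, form an integral set in $Z'\setminus\Gamma'$. Spread out the construction away from finitely many primes. For large $j$, each such $z$ reduces modulo $\mathfrak q_j$ to a point of the small diagonal of $\mathcal W^r$. Its lift therefore meets $E$ at $\mathfrak q_j$, and
$$h_E(z)\ge\theta\log B_j-O_r(1).$$

The big height $\sum h(x_i)+h(t_j)$ of $z$ is $O_r(\log B_j)$. So (1), with a small enough $\varepsilon$, gives $h_{K_{Z'}+\Gamma'}(z)\le\log B_j+O_r(1)$ on a dense open set. By Lemma 3.1(2), any dense open set contains tuples from $S_j^r$ for all large $j$. Hence (3) gives
$$(c-1)\theta\log B_j\le(\tau+1)h(t_j)+\log B_j+O_r(1).$$
Divide by $\log B_j$ and let $j\to\infty$. This bounds $c=w(r-1)$ independently of $r$, a contradiction. ∎

## 5. The sharp exponent for integral points

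Let $V$ be smooth and projective. Let $\iota:V\to\mathbb P^N$ be a morphism that is generically finite onto its image, and whose image meets $\mathbb A^N$. Let $D$ be the pull-back of the hyperplane at infinity. For $y\in(V\setminus D)(k)$, put
$$\|y\|=\max_{l,\sigma}|\sigma\iota_l(y)|^{[k:\mathbb Q]},$$
where the $\iota_l$ are the affine coordinates and $\sigma$ runs over the embeddings $k\to\mathbb C$.

**Theorem 5.1.** *Let $\Gamma\supset\operatorname{Supp}D$ be snc, and let $\pi:V\to P$ be a surjective morphism to a projective variety. Let $s\ge0$ be rational, and suppose that*
$$K_V+\Gamma+sD\succeq0\quad\text{on the generic fibre of }\pi.$$
*Let $\mathcal I\subset(V\setminus\Gamma)(k)$ be integral, with $\iota(\mathcal I)\subset\mathcal O_k^N$. Assume either*

*(a) (BL), and $\Gamma=\operatorname{Supp}D$; or*

*(b) (V).*

*Then for each $\varepsilon>0$ there is a dense open $U\subset V$ such that, uniformly in $p\in P(k)$ and $B\ge2$,*
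$$\#\{y\in\mathcal I\cap U:\pi(y)=p,\ \|y\|\le B\}\ll B^{s+\varepsilon}.$$

*Proof.* Suppose not. Then there is a generic sequence of finite sets $S_j\subset\mathcal I$, each in a fibre of $\pi$, with $\|y\|\le B_j$ on $S_j$ and
$$|S_j|/B_j^{s+\varepsilon}\to\infty.\tag{4}$$
Since $D$ is big, these points have ample height $O(\log B_j)$. Apply Lemma 3.1 with (4) as the notion of largeness. Fix an integer $m\ge\max(2,3/\varepsilon)$, and put $d=\lfloor sm\rfloor+2$.

Choose a model $Z$ of $\mathcal W^m$ on which the map $(\iota\rho_1,\dots,\iota\rho_m)$ to $\mathbb A^{Nm}$ extends to a morphism to $\mathbb P^{Nm}$. This morphism is generically finite on $Z_\eta$. Let $D_Z$ be the pull-back of the hyperplane at infinity. Coefficient by coefficient,
$$D_Z=\max_i\rho_i^*D.$$
Hence Lemma 3.2 gives
$$K_Z+\Gamma_Z\succeq-s\sum\rho_i^*D\succeq-smD_Z\quad\text{on }Z_\eta.\tag{5}$$
In case (a) we also have $\Gamma_Z\le D_Z$.

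Polynomials of degree at most $d$ on $\mathbb A^{Nm}$ define a base-point-free subsystem of $|dD_Z|$ on $Z_\eta$. By Bertini's theorem, there is a dense open set $\Omega$ of polynomials whose divisor $M$ has these properties:

* $M$ is smooth and $M+\Gamma_Z$ is snc;
* the relation (5) restricts to $M$;
* $D_Z|_M$ is big.

Adjunction gives
$$K_M+\Gamma_Z|_M\succeq(d-sm)D_Z|_M,$$
so $M\setminus\Gamma_Z$ is of log general type. In case (a) we get $K_M\succeq(d-sm-1)D_Z|_M$, so $M$ itself is of general type.

Polynomials with integer coefficients are Zariski dense, so we may choose such an $F\in\Omega$. Then $F-c\in\Omega$ for $c$ transcendental over $k(T)$. Thus the generic fibre of
$$\phi=(g,F):Z\setminus\Gamma_Z\longrightarrow\bar T\times\mathbb A^1$$
is of log general type, and in case (a) it is of general type.

Extend $\phi$ to a morphism from an snc compactification of $Z\setminus\Gamma_Z$ to $\bar T\times\mathbb P^1$. The tuples in the sets $S_j^m$ form an integral set, and on a dense open set they have height $B_j^{O(1)}$. By Proposition 4.1, there is a dense open $O\subset\mathcal W^m$ such that each fibre of $\phi$ contains $O(B_j)$ points of $S_j^m\cap O$.

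On $S_j^m$ the map $g$ is constant. The values of $F$ there are elements of $\mathcal O_k$ with all conjugates $O(B_j^{d/[k:\mathbb Q]})$, and there are $O(B_j^d)$ such elements. By Lemma 3.1(2), for large $j$,
$$\tfrac12|S_j|^m\le|S_j^m\cap O|\ll B_j^{d+1}\le B_j^{sm+3}.$$
Since $3/m\le\varepsilon$, this contradicts (4). ∎

## 6. Proofs of Theorem A, Corollary B and Theorem C

### Theorem A

Choose $n$ so that a basis $\sigma_1,\dots,\sigma_N$ of $H^0(X,nL)$ has no common zero and defines a generically finite map. Let $p:V\to X$ be the $\mathbb P^1$-bundle compactifying the total space of $\mathcal O(-L)$. Let $E_0$ be its zero section and $E_\infty$ its section at infinity. Then
$$E_\infty\sim E_0+p^*L,\qquad K_V\sim p^*K_X-E_0-E_\infty.$$
The $\sigma_l$ are functions on the total space, homogeneous of degree $n$. They define a generically finite morphism $\iota:V\to\mathbb P^N$ with $D=nE_\infty$. The preimage of the origin is $nE_0$.

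Let $b>\max(a,0)$ be rational. Then $K_X+bL\succeq0$, and
$$K_V+E_\infty+bE_\infty\sim_{\mathbb Q}p^*(K_X+bL)+(b-1)E_0.$$
So Theorem 5.1 applies with $P$ a point and $s=b/n$. Under (V) we take $\Gamma=E_0+E_\infty$. Under (BL) we take $\Gamma=E_\infty$ and require $b\ge1$.

It remains to lift rational points. Let $x\in X(k)$, and let $y$ be a nonzero vector over $x$. Outside a fixed finite set of primes, the fractional ideal generated by the $\sigma_l(y)$ has valuations divisible by $n$. Since the class group is finite, we can rescale $y$ so that this ideal lies in a fixed finite set of integral ideals. By Dirichlet's unit theorem, we can further rescale by a unit so that the numbers $\max_l|\sigma_l(y)|$ are comparable at all embeddings of $k$. The resulting lift $y_x$ satisfies $\|y_x\|\asymp H_L(x)^n$.

The set $\mathcal I=\{2^iy_x:i\ge0,\ x\in X(k)\}$ is integral with respect to $E_0+E_\infty$. Let $U_V$ be the open set that Theorem 5.1 provides for it. Over some dense open $U\subset X$, each fibre of $p$ has at most $e$ points outside $U_V$, for a fixed $e$. So for $x\in U(k)$, one of $y_x,2y_x,\dots,2^ey_x$ lies in $U_V$. Therefore
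$$\mathcal N(U,L,B)\ll(B^n)^{b/n+\varepsilon}.$$
Taking $b$ close to its lower limit and $\varepsilon$ small proves the theorem. ∎

### Corollary B

Let $X$ be Fano, so that $a(X,-K_X)=1$. Let $U$ be the complement of the Hacon–Jiang closed set and its Galois conjugates. Every subvariety $Y$ meeting $U$ has $a(Y,-K_X)\le1$. Theorem A(2), applied to a resolution of $Y$, gives the bound $B^{1+\varepsilon}$ on a dense open part of $Y$. Noetherian induction gives it on all of $U$.

The same induction applies to a smooth surface of degree at least $3$ in $\mathbb P^3$, with $L$ the hyperplane class. Indeed, the surface and all its curves other than lines have $a\le1$.

Finally, let $L$ be ample on the Fano variety $X$, and let $b>a(X,L)$ be rational. Then $H_{-K_X}\ll H_L^b$ on a dense open set, which gives the bound for $L$. ∎

### Theorem C(1)

We encode fields by invariants of tuples of integers, as in [EV1]. Let $S_n$ permute the factors of $(\mathbb A^2)^n\subset\mathbb P^{2n}$, and let $H_\infty$ be the hyperplane at infinity. Put $e=n!$. The functions
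$$\Big(\sum_ix_i^ay_i^b\Big)^{e/(a+b)},\qquad1\le a+b\le n,$$
define a finite morphism $\mathbb P^{2n}/S_n\to\mathbb P^N$. Let $V$ be a resolution of the quotient on which $\Gamma=\operatorname{Supp}D$ is snc.

The form $\omega=\bigwedge_i(dx_i\wedge dy_i)$ is invariant, so it is a rational form on $V$. Let $E$ be a prime divisor of $V$. Let $E'$ be a divisor above it on a smooth birational model of $\mathbb P^{2n}$, with ramification index $\rho$. Then
$$\operatorname{ord}_{E'}\omega+1=\rho(\operatorname{ord}_E\omega+1).$$
If $E\not\subset\Gamma$, the left side is positive, so $\operatorname{ord}_E\omega\ge0$. If $E\subset\Gamma$, the left side is at least
$$-2n\operatorname{ord}_{E'}H_\infty=-(2n/e)\rho\operatorname{ord}_ED.$$
Hence $K_V+\Gamma+(2n/e)D\succeq0$.

Let $R$ be a large constant multiple of $B$. For each field $K$ being counted, the conjugates of a pair $(\alpha,\beta)\in\mathcal A_K(R)^2$ give a rational point of the quotient, with integer coordinates of size $O(R^e)$. By Theorem 5.1(a), a fixed dense open set contains $O(R^{2n+\varepsilon})$ such points in total. Shrink this set so that the resolution is an isomorphism over it and the $x_i$ are distinct on it.

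A nonzero polynomial of bounded degree vanishes on a proportion $O(R^{-1/2})$ of $\mathcal A_K(R)^2$. So, for large $B$, each $K$ supplies $\gg R^{2n}/B$ pairs in the open set. Each resulting point determines $K=\mathbb Q(\alpha)$ and arises from at most $n$ pairs. The number of fields is therefore $O(BR^\varepsilon)$. ∎

### Theorem C(2)

The generic fibre of $\sum x_i^n:\mathbb A^n\to\mathbb A^1$ is the complement of a smooth anticanonical divisor in a smooth hypersurface. Apply Theorem 5.1(a), with $s=0$, to a resolution of this pencil on $\mathbb P^n$. For each $\varepsilon>0$ we obtain a nonzero polynomial $g$ such that, uniformly in $t$,
$$\#\{x\in\mathbb Z^n\cap[1,P]^n:\textstyle\sum x_i^n=t,\ g(x)\ne0\}\ll P^\varepsilon.\tag{6}$$
This is Hardy and Littlewood's Hypothesis K away from a hypersurface, and their deduction adapts as follows.

Put $u=4n$ if $n$ is a power of $2$, and $u=2n+1$ otherwise. For a large integer $m$, put $P=m^{1/n}$ and $f(\theta)=\sum_{1\le x\le P}e^{2\pi i\theta x^n}$. Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the union of the arcs $|\theta-a/q|\le P^{1/100-n}$ with $q\le P^{1/100}$. It has measure $O(P^{3/100-n})$. The classical major arc analysis [Va, Chapter 2 and Theorems 4.2, 4.6] gives
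$$\int_{\mathfrak M}f(\theta)^ue^{-2\pi im\theta}\,d\theta\gg P^{u-n}.$$
Off $\mathfrak M$, Weyl's inequality gives $f\ll P^{1-\delta}$ for some $\delta=\delta(n)>0$.

Take $\varepsilon=\delta/2$ in (6). Let $\Phi$ be the sum obtained by expanding $f^n$ and deleting the terms with $g(x)=0$. Then $\Phi=f^n+O(P^{n-1})$, and (6) gives $\int_0^1|\Phi|^2\ll P^{n+\delta/2}$. The integral
$$\int_0^1\Phi^2f^{u-2n}e^{-2\pi im\theta}\,d\theta$$
counts certain representations of $m$ as a sum of $u$ positive $n$-th powers. The complement of $\mathfrak M$ contributes $O(P^{u-n-\delta/2})$. On $\mathfrak M$, replacing $\Phi$ by $f^n$ costs $O(P^{u-n-97/100})$. So the integral is positive for large $m$, and $G(n)\le u$.

For $n\ge4$ a power of $2$, the bound $G(n)\ge4n$ is the classical $2$-adic obstruction. ∎

## 7. Proof of Theorem D

**Lemma 7.1.** *Assume (V) over $\mathbb Q$. Let $Y\subset\mathbb A^M$ be a closed subvariety, and let $(z_i)_{i\in J}$ be coordinates forming a transcendence basis of $\mathbb Q(Y)$. For $z\in Y(\mathbb Z)$ outside a proper closed subset, the projection of $\Lambda_z=T_zY\cap\mathbb Z^M$ to $\mathbb Z^J$ has finite index*
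$$\ll\max(1,|z_1|,\dots,|z_M|)\prod_{i\in J}\max(1,|z_i|).$$

*Proof.* Resolve the closure of $Y$ in $(\mathbb P^1)^M$. We obtain a smooth projective $Z$ on which the polar divisors $P_i$ of the coordinates have snc total support $\Gamma$. The map $Z\setminus\Gamma\to Y$ is proper, and the lifts of points of $Y(\mathbb Z)$ form an integral set.

Each $dz_i$ is a section of $\Omega^1_Z(\log\Gamma)(P_i)$. So $\omega=\bigwedge_{i\in J}dz_i$ defines an effective divisor
$$R\sim K_Z+\Gamma+\sum_{i\in J}P_i.$$
Take $z$ outside $R$, in the locus where the resolution is an isomorphism. The index in question, $I(z)$, is the absolute value of $\omega$ on a basis of $\Lambda_z$.

Let $\lambda_{R,p}$ be the local heights of $R$. For $p$ outside a fixed finite set, $z$ is a $\mathbb Z_p$-point of a smooth model of $Z\setminus\Gamma$. The tangent lattice of this model maps into $\Lambda_z\otimes\mathbb Z_p$. Hence $v_p(I(z))\log p\le\lambda_{R,p}(z)$.

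At each remaining prime the same inequality holds up to $O(1)$. Indeed, the preimage of $Y(\mathbb Z_p)$ in $(Z\setminus\Gamma)(\mathbb Q_p)$ is compact, so the differential of the map to $\mathbb A^M$ is bounded on it.

Summing over $p$ gives
$$\log I(z)\le h_R(z)+O(1)=h_{K_Z+\Gamma}(z)+\sum_{i\in J}\log\max(1,|z_i|)+O(1).$$
Now apply (1) with $A=\sum_{i=1}^MP_i$ and $\varepsilon=1/M$. ∎

### The case $Q=1$

Suppose this case fails. Then there are systems $f_j$, boxes $\mathcal B_j$ with $1\le B_{j,i}\le B_j$, and sets $S_j$ of solutions as in the theorem, with $|S_j|\to\infty$. In particular $B_j\to\infty$. Apply Lemma 3.1 with $V^\circ=\mathbb A^M$ and (L1), $\gamma=0$. By Lemma 3.1(1), $f_j$ vanishes on $\mathcal W_{t_j}$ for large $j$.

For $x\in S_j$, the lattice $\Lambda_x=T_x\mathcal W_{t_j}\cap\mathbb Z^M$ has rank $w$ and has no nonzero vector in $B_j^\varepsilon\mathcal B_j$. Divide the $i$-th coordinate by $B_{j,i}$. By Minkowski's theorem, the rescaled lattice has covolume $\gg B_j^{\varepsilon w}$. So there is a set $I$ of $w$ coordinates whose Plücker coordinate satisfies
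$$|p_I(\Lambda_x)|\gg B_j^{\varepsilon w}B_{j,I},\qquad\text{where }B_{j,I}=\prod_{i\in I}B_{j,i}.\tag{7}$$
After a refinement, $I$ is independent of $x$ and $j$. The coordinates in $I$ then form a transcendence basis of $\mathbb Q(\mathcal W)$ over $\mathbb Q(T)$.

Let $r>r_0$, and let $Y\subset(\mathbb A^M)^r$ be the closure of the image of $\mathcal W^r$. By Lemma 3.1(3), $Y$ is birational to $\mathcal W^r$, and some set $J_0$ of coordinates in the first $r_0$ blocks is a transcendence basis of $\mathbb Q(\mathcal W^{r_0})$. Adding the coordinates $I$ in each later block gives a transcendence basis $J$ of $\mathbb Q(Y)$.

By Lemma 3.1(2), for large $j$ we can choose $z=(x_1,\dots,x_r)\in S_j^r$ in any prescribed dense open subset of $Y$. For general $z$, the kernel of $\Lambda_z\to\mathbb Z^{J_0}$ is $\bigoplus_{i>r_0}\Lambda_{x_i}$. Indeed, it contains this saturated lattice and has the same rank.

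The projection $\Lambda_z\to\mathbb Z^J$ is therefore block triangular. Its index is at least $\prod_{i>r_0}|p_I(\Lambda_{x_i})|$. Comparing (7) with Lemma 7.1 gives
$$(B_j^{\varepsilon w}B_{j,I})^{r-r_0}\ll_rB_j^{1+Mr_0}B_{j,I}^{\,r-r_0}.$$
This is impossible once $\varepsilon w(r-r_0)>1+Mr_0$.

### The general case

We may assume $B\ge M+1$. Let $S$ be the set to be counted, and choose a prime $q$ with $2Q<q\le4Q$. For $x\in S$, call the integer solutions of $df_x(\xi)=0$ in $B^\varepsilon\mathcal B$ *short*. No nonzero short $\xi$ is divisible by $q$, since otherwise $\xi/q,2\xi/q,\dots,\xi$ would all be short.

Choose $\lambda\in\{0,\dots,q-1\}^M$ uniformly at random. For a given $x$, with probability at least $1/2$, no nonzero short $\xi$ has $\lambda\cdot\xi\equiv0\pmod q$. Fix a $\lambda$ with this property for at least half of $S$. For some $c\in\{0,\dots,q-1\}$, at least $|S|/2q$ of these points extend to integer solutions of
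$$f(x)=0,\qquad\lambda\cdot x=c+qy.$$

Here $|y|\le B':=(M+1)B\le B^2$. At these solutions, the linearized system has no nonzero integer solution in $(B')^{\varepsilon/2}(\mathcal B\times[-B',B'])$. The case $Q=1$, in $M+1$ variables and with $\varepsilon/2$, gives $|S|/2q=O(1)$. ∎

## 8. Proof of Theorem E

**Proposition 8.1.** *Assume (V) over $\mathbb Q$. Fix positive integers $n,n',c$. A number field $F$ of degree $n'$ has $O_{n,n',c,\varepsilon}(\Delta_F^\varepsilon)$ extensions $K/F$ of degree $n$ whose different $\mathfrak d=\mathfrak d_{K/F}$ divides $c$.*

*Proof.* Put $\nu=nn'$. Every such $K$ has $\Delta_K\asymp\Delta_F^n$. Let $R$ be a large constant multiple of $\Delta_F^n$, and put $Q_0=R^\nu\Delta_F^{-n/2}$. Then $|\mathcal A_K(R)|\asymp Q_0$.

**Step 1: good tuples.** Call $\alpha=(\alpha_1,\dots,\alpha_s)\in\mathcal A_K(R)^s$ *good* if it spans $\mathcal O_K$ over $\mathbb Z$, and $|\sigma\alpha_1-\sigma'\alpha_1|\ge\kappa R$ for all distinct embeddings $\sigma,\sigma'$ of $K$. We claim that at least half the tuples are good, for suitable $s$ and $\kappa>0$ depending only on $\nu$.

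A tuple that does not span lies in a subgroup of prime index $p\le\nu!R^\nu$. There are fewer than $p^\nu$ subgroups of index $p$. Each contains a proportion at most $\min(2/3,\,1/p+R^{-1/2})$ of the box. So the proportion of tuples that do not span is at most
$$\sum_pp^\nu\min(2/3,2/p)^s+(\nu!R^\nu)^{\nu+1}(2R^{-1/2})^s.$$
This is less than $1/4$ for large $s$, uniformly in $R\ge16$.

For $\sigma\ne\sigma'$, the linear form $\sigma-\sigma'$ has norm $\gg1$ on $K\otimes\mathbb R$. So some reduced basis vector satisfies $|(\sigma-\sigma')\omega_i|\gg|\omega_i|$. Varying its coefficient shows that the second condition fails for a proportion $O(\kappa+R^{-1/2})$ of tuples. This proves the claim.

**Step 2: one system for all $K$.** Put $d=\max(n,3)$, and let $\mu$ run over the monomials in $X_1,\dots,X_s$ of degrees $1$ to $d$. By Weyl's theorem on multisymmetric functions, the corresponding power sums embed $Y=(\mathbb A^s)^n/S_n$ as a closed subvariety of affine space. A good tuple gives a point
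$$x(\alpha)=(\operatorname{Tr}_{K/F}\mu(\alpha))_\mu\in Y(F),$$
with coordinates in $\mathcal O_F$ of size $O(R^{\deg\mu})$. This point determines $K$ up to $F$-isomorphism, and it arises from at most $n$ tuples in $K$.

Fix generators of the ideal of $Y$. Expand these generators and all coordinates in a reduced basis $(\theta_l)$ of $\mathcal O_F$. This gives a system over $\mathbb Q$ of bounded degree in a bounded number of variables. The points $x(\alpha)$ are integer solutions in the box with $B_{\mu,l}=CR^{\deg\mu}/|\theta_l|$, for a large constant $C$. Put $B=CR^d$, so that $1\le B_{\mu,l}\le B$.

**Step 3: the linearized system.** For $\xi\in K^s$ and $P\in\mathcal O_F[X_1,\dots,X_s]$, write
$$\partial_\xi P=\sum_i\xi_i\frac{\partial P}{\partial X_i}(\alpha).$$
The conjugates of $\alpha$ are distinct, so the quotient map to $Y$ is étale there. Hence $\xi\mapsto(\operatorname{Tr}_{K/F}\partial_\xi\mu)_\mu$ identifies $K^s$ with the $F$-vector space $T_{x(\alpha)}Y$. The vectors counted in Theorem D therefore satisfy
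$$\operatorname{Tr}_{K/F}\partial_\xi\mu\in\mathcal O_F,\qquad|\operatorname{Tr}_{K/F}\partial_\xi\mu|\ll B^\varepsilon R^{\deg\mu}.\tag{8}$$

We first bound the denominators of $\xi$. Suppose $\deg P\le2$ and $P(\alpha)=0$. For every $i$,
$$\operatorname{Tr}_{K/F}(\alpha_i\,\partial_\xi P)=\operatorname{Tr}_{K/F}\partial_\xi(X_iP)\in\mathcal O_F.$$
The $\alpha_i$ span $\mathcal O_K$, so $\partial_\xi P\in\mathfrak d^{-1}$. For the same reason, such polynomials $P$ generate the kernel of $\mathcal O_F[X]\to\mathcal O_K$. Thus $\partial_\xi$ induces an $\mathcal O_F$-derivation $\mathcal O_K\to K/\mathfrak d^{-1}$ sending $\alpha_i$ to $\xi_i$. The different annihilates $\Omega_{\mathcal O_K/\mathcal O_F}$, so
$$\xi_i\in\mathfrak d^{-2}\subset c^{-2}\mathcal O_K.$$

Next we bound the size of $\xi$. Over each embedding of $F$, the Vandermonde matrix of the $n$ conjugates of $\alpha_1/R$ has bounded inverse. So (8) for $\mu=X_1,\dots,X_1^n$ gives $|\xi_1|\ll B^\varepsilon R$. Then (8) for $\mu=X_1^jX_i$, with $0\le j<n$, gives $|\xi_i|\ll B^\varepsilon R$.

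It follows that there are $O(B^{\varepsilon\nu s}Q_0^s)$ vectors $\xi$ satisfying (8).

**Step 4: conclusion.** By Theorem D, all the fields together give $O(B^{\varepsilon\nu s}Q_0^s)$ points $x(\alpha)$. By Steps 1 and 2, each field gives $\gg Q_0^s$ points, and non-isomorphic fields give different points. So there are $O(B^{\varepsilon\nu s})$ fields. Since $B\ll\Delta_F^{nd}$ and $\varepsilon$ is arbitrary, the proposition follows. ∎

*Proof of Theorem E.* (1) By class field theory, each character of $\mathrm{Cl}(K)$ of order dividing $\ell$ defines an unramified cyclic extension of $K$ of degree at most $\ell$. At most $\ell$ characters define the same extension. Apply Proposition 8.1 with $c=1$.

(2) We may take $m>1$ squarefree. Let $F=\mathbb Q(m^{1/n!})$. It has degree $n!$, is totally ramified at every prime dividing $m$, and satisfies $\Delta_F\ll m^{n!}$.

Let $K$ be one of the fields being counted. At primes $p>n$, it is at most tamely ramified, with indices dividing $n!$. By Abhyankar's lemma, $KF/F$ is unramified above these primes. Above primes $p\le n$, the exponent of the different is bounded in terms of $n$. Hence $\mathfrak d_{KF/F}$ divides an integer depending only on $n$.

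Proposition 8.1 leaves $O(m^\varepsilon)$ possibilities for $KF$, and each has $O_n(1)$ subfields.

(3) Let $\mathfrak m$ be the product of the primes of $k$ that ramify in the extension and do not divide $n!$. Each of them is tame, so it divides the discriminant to a power at least $i(G)$. Thus $\mathrm N\mathfrak m\le B^{1/i(G)}$. For each value of $\mathrm N\mathfrak m$, apply (2) in degree $n[k:\mathbb Q]$ with $m=n!\,\Delta_k\,\mathrm N\mathfrak m$. ∎
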